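\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\RG}{\mathbf{R}\Gamma}
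\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title[BCM test ideals via derived algebras]{Big Cohen-Macaulay test ideals in equal characteristic zero via derived algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F18, 14B05, 13D22}
\keywords{Multiplier ideals, Big Cohen-Macaulay algebras, Rational singularities}

\begin{document}

\begin{abstract}
Let $R$ be a complete normal local domain containing $\Q$. Without passing to positive characteristic, we construct a big Cohen-Macaulay $R^+$-algebra $B$ such that $\tau_B(R,\Delta)$ is the multiplier ideal $\J(R,\Delta)$ whenever $K_R+\Delta$ is $\Q$-Cartier on the punctured spectrum. Yamaguchi obtained such an equality for completions of rings essentially of finite type over $\C$, with $K_R+\Delta$ $\Q$-Cartier everywhere. We also show that the equality fails for some big Cohen-Macaulay algebras. The cone over a smooth cubic surface is not BCM-rational, which disproves a conjecture of Ma and Schwede. More generally, a standard graded domain over $\C$ is BCM-rational exactly when it defines a variety of minimal degree.
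\end{abstract}

\maketitle

\section{Introduction}

An algebra $B$ over a Noetherian local ring $(R,\m)$ is called big Cohen-Macaulay if each system of parameters of $R$ is a $B$-regular sequence. Such algebras were constructed by Hochster and Huneke \cite{HH92}, \cite{HH95} when $R$ contains a field, and by Andr\'e \cite{And} in the remaining case. Ma and Schwede \cite{MS} attached to $B$ and a pair $(R,\Delta)$ the BCM test ideal $\tau_B(R,\Delta)$. In positive characteristic it recovers the test ideal of tight closure theory, for every big Cohen-Macaulay $R^+$-algebra $B$.

In characteristic zero it should be compared with the multiplier ideal. Suppose that $K_R+\Delta$ is $\Q$-Cartier. The methods of \cite{MS} give $\tau_B(R,\Delta)\subseteq\J(R,\Delta)$ for suitably large $B$; see also Schwede's recent factorization theorem \cite{Schw}. Yamaguchi \cite[Theorem 6.4]{Yam} proved equality when $R$ is the completion of a ring essentially of finite type over $\C$ and $B$ is a completed ultraproduct of big Cohen-Macaulay algebras of positive characteristic, such as the one of Schoutens \cite{Scho}.

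That proof rests on the reduction of multiplier ideals to test ideals. De Fernex and Hacon \cite{dFH} defined multiplier ideals without the $\Q$-Cartier hypothesis, and the reduction theorem extends to numerically $\Q$-Gorenstein varieties \cite{dFDTT}. In general, however, it is open even whether strongly $F$-regular type implies klt type \cite[Conjecture 1.1]{AA}. The de Fernex--Hacon ideal has been described by means of the canonical modules of all regular alterations \cite{McD}, \cite[Theorem D]{EMRS}. Our main result computes it with one big Cohen-Macaulay algebra, and needs neither the finite type hypothesis nor the $\Q$-Cartier hypothesis at the closed point.

\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $(R,\m)$ be a complete normal local domain containing $\Q$, of dimension at least two. There is a big Cohen-Macaulay $R^+$-algebra $B$ such that $\J(R,\Delta)\subseteq\tau_B(R,\Delta)$ for every effective $\Q$-Weil divisor $\Delta$, and
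\[
\tau_B(R,\Delta)=\J(R,\Delta)
\]
whenever $K_R+\Delta$ is $\Q$-Cartier on $\Spec R\setminus\{\m\}$. In particular, if $R$ has an isolated singularity, then equality holds for all $\Delta$.
\end{thm}

The theorem applies to the completion of any excellent normal local $\Q$-algebra of dimension at least two. The algebra $B$ is not constructed as an ultraproduct, and we make no new claim about Schoutens' algebra. As noted in \cite{EMRS}, earlier constructions of big Cohen-Macaulay algebras in characteristic zero pass through positive or mixed characteristic. Ours does not.

We start from Roberts' observation that the derived global sections of a resolution form a maximal Cohen-Macaulay complex, which is also a commutative dg algebra (see \cite[Proposition 3.20]{IMSW}). We kill its positive cohomology by adjoining variables, a technique due to Tate \cite{Tate} and Sullivan \cite{Sul}; compare also To\"en's affine stacks \cite{Toe}. To treat divisors that are not $\Q$-Cartier, we first adjoin variables with values in a sheaf on a Riemann--Zariski space. This sheaf is modeled on the nef envelopes of Boucksom, de Fernex and Favre \cite{BdFF}.

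It is natural to ask whether the choice of $B$ matters. Ma and Schwede conjectured that rational singularities in characteristic zero are BCM-rational, that is, that $H^d_\m(R)\to H^d_\m(B)$ is injective for \emph{every} big Cohen-Macaulay algebra $B$ \cite[Conjecture 3.9]{MS}. Yamaguchi \cite[Section 9]{Yam} reduced this to a variant of a question of Dietz and R.G.\ \cite[Question 2.7]{DRG}. Adjoining variables also shows that the conjecture is false.

\begin{thm}[Theorems \ref{graded} and \ref{classification}]\label{intro graded}
Let $k$ be a field of characteristic zero and $R$ a finitely generated $\N$-graded Cohen-Macaulay $k$-algebra of dimension $d\ge2$ with $R_0=k$. Put $\m=R_{>0}$.
\begin{enumerate}
\item There is a big Cohen-Macaulay $\widehat R$-algebra $B$ with
\[
\Ker\bigl(H^d_\m(R)\to H^d_\m(B)\bigr)=H^d_\m(R)_{\ge 2-d}.
\]
\item If $k$ is algebraically closed and $R$ is a standard graded domain, then $R_\m$ is BCM-rational if and only if $\Proj R$ is a variety of minimal degree.
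\end{enumerate}
\end{thm}

For the cone over a smooth cubic surface this gives $\tau_B(\widehat R,0)=\m\widehat R$, although the multiplier ideal is trivial. We also settle the questions of Yamaguchi and Dietz--R.G., and show that tensor products and finite extensions of seeds need not be seeds in characteristic zero.

Section 2 fixes definitions. Section 3 turns certain derived algebras into big Cohen-Macaulay algebras, and Section 4 contains the geometry on the Riemann--Zariski space. Theorem \ref{intro main} is proved in Section 5. Theorem \ref{intro graded} is proved in Section 6, which does not depend on Sections 3--5. Section 7 lists what remains open.

\section{Preliminaries}

Complexes are indexed cohomologically, and $D^{\ge a}$ denotes the complexes with no cohomology in degrees less than $a$. The following setting is in force until the end of Section 5.

\begin{setting}\label{setting}
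Let $(R,\m)$ be a complete normal local domain containing $\Q$, of dimension $d\ge2$. Put $X=\Spec R$ and $U=X\setminus\{\m\}$. Let $F$ be the fraction field of $R$ and $R^+$ the integral closure of $R$ in an algebraic closure $\overline F$. Fix a canonical divisor $K_R\ge0$ and put $\omega_R=R(K_R)$. Then $E=H^d_\m(\omega_R)$ is an injective hull of $R/\m$. The letters $\Delta,\Delta'$ denote effective $\Q$-Weil divisors on $X$. We call $\Delta$ \emph{admissible} if $K_R+\Delta$ is $\Q$-Cartier on $U$.
\end{setting}

\subsection{Multiplier ideals}
All resolutions are taken to be projective. Log resolutions exist in our setting by Hironaka's theorem; see \cite{Tem}.

\begin{defn}
If $K_R+\Delta$ is $\Q$-Cartier and $\mu:X'\to X$ is a log resolution of $(X,\Delta)$, set
\[
\J(R,\Delta)=H^0\bigl(X',\sO_{X'}(K_{X'}-\lfloor\mu^*(K_R+\Delta)\rfloor)\bigr).
\]
For arbitrary $\Delta$, set $\J(R,\Delta)=\sum_{\Delta'}\J(R,\Delta')$, where $\Delta'\ge\Delta$ runs over the divisors with $K_R+\Delta'$ $\Q$-Cartier.
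\end{defn}

The two definitions agree when both apply. On varieties the second gives the multiplier ideal of de Fernex and Hacon \cite[Section 5]{dFH}.

Suppose that $K_R+\Delta'$ is $\Q$-Cartier, let $\mu$ be a log resolution of $(X,\Delta')$, and put $D=\mu^*(K_R+\Delta')$. Then $\omega_R\subseteq H^0(X',\sO_{X'}(\lfloor D\rfloor))$. By Grothendieck duality and local duality, the induced map on $H^d_\m$ is Matlis dual to the inclusion $\J(R,\Delta')\subseteq R$ (see \cite[Section 2.2]{MS}). Thus
\begin{equation}\label{duality}
\Ker\Bigl(E\to H^d_\m\bigl(\RG(X',\sO_{X'}(\lfloor D\rfloor))\bigr)\Bigr)=\Ann_E\J(R,\Delta').
\end{equation}

A line bundle on a projective $X$-scheme is \emph{nef} if it has nonnegative degree on every curve in the closed fiber. It is then nef on every fiber. We use the following case of the relative Kawamata--Viehweg vanishing theorem. Bigness is automatic here, and the second assertion is dual to the first.

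\begin{thm}[{Murayama \cite[Theorem A]{Mur}}]\label{KV}
Let $Y\to X$ be projective, surjective and generically finite, with $Y$ regular and integral. Let $L$ be a nef line bundle on $Y$. Then $H^j(Y,\omega_Y\otimes L)=0$ for $j>0$. Equivalently, $\RG_\m\RG(Y,L^{-1})\in D^{\ge d}$.
\end{thm}

\subsection{Big Cohen-Macaulay algebras}
Regular sequences are required to generate a proper ideal. A local ring of dimension $d$ is \emph{BCM-rational} if it is Cohen-Macaulay and its $d$-th local cohomology injects into that of every big Cohen-Macaulay algebra.

\begin{defn}\label{def tau}
Let $B$ be a big Cohen-Macaulay $R^+$-algebra. Choose a normal finite extension $R\subseteq S\subseteq R^+$, with induced map $\rho:\Spec S\to X$, such that $\rho^*(K_R+\Delta)$ is integral. Put $M=S(\rho^*(K_R+\Delta))\supseteq\omega_R$ and
\[
0_E^{B,\Delta}=\Ker\bigl(E\to H^d_\m(M\otimes_SB)\bigr),\qquad \tau_B(R,\Delta)=\Ann_R0_E^{B,\Delta}.
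\]
\end{defn}

This does not depend on $S$. Indeed, if $S'\supseteq S$ gives the module $M'$, then $M\otimes_SS'\to M'$ is an isomorphism in codimension one, hence on $H^d_\m$, and $H^d_\m(M\otimes_SB)=H^d_\m(M)\otimes_SB$.

If $m(K_R+\Delta)=\Div f$ and $f^{1/m}\in S$, then $M=f^{-1/m}S$, and we recover the definition of \cite{MS}. The general definition is the module closure description of \cite[Section 7]{Yam}. For $\Delta=0$ we may take $S=R$ and allow any big Cohen-Macaulay $R$-algebra $B$. We then get $\Ann_R\Ker(E\to E\otimes_RB)$, the test ideal of P\'erez and R.G.\ \cite{PRG}.

The next lemma holds over any Noetherian local ring of dimension $d$.

\begin{lem}\label{completion}
Let $B_0$ be an $R$-algebra with $H^i_\m(B_0)=0$ for $i<d$ and $H^d_\m(B_0)\neq0$. Then its $\m$-adic completion $B$ is big Cohen-Macaulay, and $N\otimes_RB_0=N\otimes_RB$ for every $\m$-power torsion module $N$.
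\end{lem}

\begin{proof}
Let $\x$ be a system of parameters. We have $(\x)B_0\ne B_0$, since $H^d_\m(B_0)\ne0$. The Koszul complex satisfies
\[
K(\x;B_0)\simeq K(\x;R)\otimes_R\RG_\m(B_0)\simeq K(\x;H^d_\m(B_0))[-d]\in D^{\ge0}.
\]
So $\x$ is Koszul-regular on $B_0$, hence quasi-regular \cite[Tag 062D]{Stacks}, hence regular on $B$ \cite[Theorem 8.5.1]{BH}. The last assertion follows from $B/\m^tB=B_0/\m^tB_0$.
\end{proof}

\section{Big Cohen-Macaulay algebras constructed via derived algebras}

Let $\mathcal C$ be the derived $\infty$-category of modules over a commutative $\Q$-algebra or a sheaf of such, with unit object $\mathbf 1$. A \emph{derived algebra} is a commutative algebra object of $\mathcal C$ in the sense of \cite{Lur}. The reader may think of commutative dg algebras. A derived algebra with cohomology only in degree zero is an ordinary commutative algebra.

Given a derived algebra $A$, an object $G$ and a morphism $\alpha:G[-1]\to A$, form the pushout
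\[
A\langle G\rangle=A\otimes_{\Sym(G[-1])}\mathbf 1
\]
along $\alpha$ and the zero map. In dg terms this is $A\otimes\Sym G$ with differential twisted by $\alpha$. The composite $G[-1]\to A\to A\langle G\rangle$ is zero. Filtering by the degree in $G$ writes $A\langle G\rangle$ as the colimit of a sequence $A=A_0\to A_1\to\cdots$ with
\begin{equation}\label{filtration}
\operatorname{cone}(A_{r-1}\to A_r)\simeq A\otimes\Sym^rG.
\end{equation}
Since we work over $\Q$, the object $\Sym^rG$ is a direct summand of $G^{\otimes r}$.

\begin{prop}\label{discrete}
Let $A$ be a derived $R^+$-algebra with $A\in D^{\ge0}$ and $\RG_\m(A)\in D^{\ge d}$. Then there is a map of derived $R^+$-algebras $A\to B_0$ such that $B_0$ is an ordinary algebra, $H^i_\m(B_0)=0$ for $i<d$, and $H^d_\m(A)\to H^d_\m(B_0)$ is injective.
\end{prop}

\begin{proof}
Let $W=\bigoplus_{j\ge1}H^j(A)[1-j]$, a graded $\Q$-vector space in nonnegative degrees, and put $G=R^+\otimes_\Q W$. Choose a map $G[-1]\to A$ whose restriction to $W[-1]$ induces the identity on $H^j$ for $j\geq 1$. Set $A'=A\langle G\rangle$. Then $H^j(A)\to H^j(A')$ is zero for all $j\ge1$.

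By \eqref{filtration}, the cone $Q$ of $A\to A'$ has an exhaustive filtration whose graded pieces are direct sums of complexes $A[-a]$ with $a\ge0$. Hence $Q\in D^{\ge0}$ and $\RG_\m(Q)\in D^{\ge d}$. It follows that $A'$ satisfies the hypotheses on $A$ and that $H^d_\m(A)\to H^d_\m(A')$ is injective. The colimit $B_0$ of $A\to A'\to A''\to\cdots$ has the required properties.
\end{proof}

\section{The Riemann--Zariski space}

\subsection{Basic notions}
A \emph{model} is a normal integral scheme $Y$, projective and surjective over $X$, whose function field is a finite extension of $F$ inside $\overline F$. Models form a cofiltered system in which the regular ones are cofinal.

A \emph{Galois model} is the normalization $\nu:Y\to X'$ of a resolution $X'$ of $X$ in a finite Galois extension of $F$. These are also cofinal, and $X'$ may be taken to dominate any given resolution. To see this, dominate a given model by the normalized join $Y_1$ of its conjugates in a Galois closure, and let $X'$ dominate the quotient of $Y_1$ by the Galois group.

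Let $(\Y,\sO)$ be the limit of all models as a locally ringed space. It is a spectral space, and the stalks of $\sO$ are valuation rings of $\overline F$. We use the following standard facts. (Such spaces are also the main tool of \cite{Mur}.)
\begin{enumerate}[(a)]
\item Torsion-free $\sO$-modules are flat. A locally finitely generated $\sO$-submodule of $\overline F$ with nonzero stalks is invertible, and comes from a Cartier divisor on some model.
\item The functor $\RG(\Y,-)$ commutes with filtered colimits in $D^{\ge0}$. The cohomology of the pullback of a coherent sheaf on a model is the colimit of the cohomology of its pullbacks to higher models \cite[Tag 0A37]{Stacks}.
\end{enumerate}
By (b) and Lazard's theorem, if $P$ is a bounded complex of flat modules over a subring $S\subseteq R^+$ and $\sF$ is a bounded below complex on $\Y$, then
\begin{equation}\label{projection}
P\otimes_S\RG(\Y,\sF)\simeq\RG(\Y,P\otimes_S\sF).
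\end{equation}

Write $\RG_Z(\sF)=\RG_\m\RG(\Y,\sF)$, with cohomology $H^i_Z(\sF)$. By (b) and Theorem \ref{KV},
\begin{equation}\label{vanishing}
\RG_Z(\sL^{-1})\in D^{\ge d}\quad\text{if $\sL$ is the pullback of a nef line bundle on a model.}
\end{equation}

Fix a system of parameters $x_1,\dots,x_d$, and let
\[
\check C=\Bigl[\bigoplus_iR_{x_i}\to\cdots\to R_{x_1\cdots x_d}\Bigr]
\]
be the \v Cech complex, in degrees $0,\dots,d-1$. For any module $N$ we have $H^{d-1}(\check C\otimes N)=H^d_\m(N)$. Put $\sO_*=\bigcup_t(\m\sO)^{-t}\subseteq\overline F$. In a stalk $V$ of $\sO$, one of the $x_i$ divides the others, and $\check C\otimes V\simeq V[1/x_i]$. Hence $\check C\otimes_R\sO\simeq\sO_*$. By \eqref{projection}, every flat sheaf $\sF$ satisfies
\begin{equation}\label{flat}
\RG_Z(\sF)\simeq\RG(\Y,\sF\otimes\sO_*/\sO)[-1]\in D^{\ge1}.
\end{equation}

\begin{lem}\label{lower}
Suppose that $m(K_R+\Delta')=\Div f$, and let $g=f^{1/m}\in R^+$. Then multiplication by $g$ maps $\omega_R$ into $R^+$, and the induced map $E\to H^d_Z(\sO)$ has kernel $\Ann_E\J(R,\Delta')$. In particular, $H^d_Z(\sO)\neq0$.
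\end{lem}

\begin{proof}
Let $\nu:Y\to X'$ be a Galois model whose function field contains $g$ and for which $\mu:X'\to X$ is a log resolution of $(X,\Delta')$. Put $D=\mu^*(K_R+\Delta')$, so that $\nu^*D=\Div g$. Multiplication by $g$ factors as
\[
\omega_R\to\RG(X',\sO_{X'}(\lfloor D\rfloor))\to\RG(Y,\sO_Y(\nu^*D))\xrightarrow[\sim]{\ g\ }\RG(Y,\sO_Y).
\]
The middle map is split by the normalized field trace. So the kernel on $H^d_\m$ is given by \eqref{duality}. Such models are cofinal, which proves the first assertion. For the second, take $0\neq f\in R(-K_R)$ and $\Delta'=\Div f-K_R$, and note that $\J(R,\Delta')\ne0$.
\end{proof}

\subsection{Nef lattices}
Let $\Delta$ be admissible. Choose $S$ in Definition \ref{def tau} to contain $m$-th roots of finitely many local equations of a Cartier multiple $m(K_R+\Delta)|_U$. Then $M$ is invertible on the punctured spectrum of $S$. So $\check C\otimes_RM$ is a complex of flat $S$-modules, and its tensor product with $\sO$ is quasi-isomorphic to the invertible $\sO_*$-module $\sM=M\sO_*\subseteq\overline F$. By \eqref{projection},
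\begin{equation}\label{twist}
(\check C\otimes_RM)\otimes_S\RG(\Y,\sF)\simeq\RG(\Y,\sM\otimes\sF),
\end{equation}
naturally in the bounded below complex $\sF$. For $\eta\in E$, let $\theta_\eta$ be its image under
\[
E=H^{d-1}(\check C\otimes\omega_R)\to H^{d-1}(\check C\otimes M)\to H^{d-1}(\Y,\sM).
\]

\begin{defn}
A \emph{lattice} for $\Delta$ is a sheaf $\sL=\sO(P)\subseteq\overline F$, where $P$ is a Cartier divisor on a model $\pi:Y\to X$ that agrees with $-\pi^*(K_R+\Delta)$ over $U$. It is \emph{nef}, or \emph{numerically trivial}, if $P$ is.
\end{defn}

Every lattice satisfies $\sL^{-1}\otimes\sO_*=\sM$. The lattice generated by $(S:M)$ is globally generated, hence nef. The sum of two nef lattices is a nef lattice. Indeed, on a model where $L$, $L'$ and $L+L'$ are all invertible, the restriction of $L+L'$ to any curve receives a nonzero map from that of $L$ or that of $L'$.

If $d=2$, there is a numerically trivial lattice. To find one, take any lattice on a regular model. The intersection form on the curves of the closed fiber is negative definite \cite[Lemma 14.1]{Lip}, so adding a rational combination of these curves makes the divisor numerically trivial. The resulting $\Q$-divisor becomes Cartier on a model containing roots of its local equations.

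\begin{defn}
If $d\ge3$, let $\sP_\Delta$ be the union of all nef lattices for $\Delta$. If $d=2$, let $\sP_\Delta$ be a numerically trivial lattice for $\Delta$.
\end{defn}

In either case $\sP_\Delta$ is flat and is a filtered union of nef lattices.

\begin{prop}\label{depth}
Let $r\ge1$ and let $\Delta_1,\dots,\Delta_r$ be admissible. Then
\[
\RG_Z(\sP_{\Delta_1}\otimes\cdots\otimes\sP_{\Delta_r})[-r(d-2)]\in D^{\ge d}.
\]
\end{prop}

\begin{proof}
If $d=2$, the tensor product is a numerically trivial line bundle, and \eqref{vanishing} applies. If $d\ge3$ and $r\ge2$, then $1+r(d-2)\ge d$, and \eqref{flat} applies. It remains to show that $H^1_Z(\sP_\Delta)=0$ when $d\ge3$.

By \eqref{flat}, this group is the colimit of $H^0(\Y,\sL\sO_*/\sL)$ over the nef lattices $\sL$. Let $s$ be a section of $\sL\sO_*/\sL$, and let $\sL'\subseteq\sL\sO_*$ be the preimage of $\sO s$. It is locally finitely generated and equals $\sL$ over $U$, so it is a lattice. The section $s$ vanishes in $\sL'\sO_*/\sL'$. Therefore it suffices to prove that $\sL'$ is nef.

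Choose a model on which $\sL\subseteq\sL'$ come from line bundles $L\subseteq L'$ and $s$ comes from a global section of $L'/L$. This section generates $L'/L$, by Nakayama's lemma. Let $\gamma$ be a curve in the closed fiber. If $L|_\gamma\to L'|_\gamma$ is nonzero, then $\deg L'|_\gamma\ge\deg L|_\gamma\ge0$. Otherwise $L'|_\gamma=(L'/L)|_\gamma$ is generated by $s$, and has degree zero.
\end{proof}

\begin{lem}\label{null}
Let $\eta\in\Ann_E\J(R,\Delta)$ and let $\sL$ be a nef lattice for $\Delta$. Then the boundary map $H^{d-1}(\Y,\sM)\to H^d_Z(\sL^{-1})$ sends $\theta_\eta$ to zero.
\end{lem}

\begin{proof}
We may enlarge $\sL$, since this shrinks $\sL^{-1}$. Replace it by the sum of its finitely many Galois conjugates, each of which is a nef lattice for $\Delta$. Then $\sL=\sO(P)$ for a Galois-invariant divisor $P$ on a Galois model $\nu:Y\to X'$. Hence $P=\nu^*N$, where $N$ is a nef $\Q$-divisor on the resolution $\mu:X'\to X$ and $\mu_*N=-(K_R+\Delta)$.

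After passing to a higher resolution, we may assume that there is an effective divisor $H$ with $-H$ ample, and a simple normal crossing divisor $\Sigma$ containing the exceptional locus and the supports of $N$, $H$ and $\mu_*^{-1}\Delta$. Choose a small rational $\varepsilon>0$ with $\lfloor-N+\varepsilon H\rfloor=\lfloor-N\rfloor$. Choose $m\ge2$ such that $m(N-\varepsilon H)$ is a very ample Cartier divisor.

There is a member $H'\in|m(N-\varepsilon H)|$ such that $\Sigma+H'$ is reduced with simple normal crossings. Indeed, stratify the reduced closed fiber by smooth varieties, each contained in or disjoint from each component of $\Sigma$. By Bertini's theorem over $R/\m$, some hyperplane is transverse to all strata. Any lift of it to $R$ has the required property at every closed point, hence everywhere.

Put
\[
D=-N+\varepsilon H+\tfrac1mH',\qquad \Delta'=\Delta+\mu_*\bigl(\varepsilon H+\tfrac1mH'\bigr)\ge\Delta.
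\]
Then $mD$ is principal and $\mu_*D=K_R+\Delta'$. So $K_R+\Delta'$ is $\Q$-Cartier, $D=\mu^*(K_R+\Delta')$, and $\mu$ is a log resolution of $(X,\Delta')$. Moreover $\lfloor D\rfloor=\lfloor-N\rfloor$, so $\nu^*\lfloor D\rfloor\le-P$. We obtain maps
\[
\omega_R\to\RG(X',\sO_{X'}(\lfloor D\rfloor))\to\RG(\Y,\sL^{-1}).
\]
By naturality of the boundary map, the boundary of $\theta_\eta$ is the image of $\eta$ under $H^d_\m$ of this composite. Since $\J(R,\Delta')\subseteq\J(R,\Delta)$ kills $\eta$, that image is zero by \eqref{duality}.
\end{proof}

Multiplication $\sP_\Delta\otimes\sM\to\sO_*$ turns $\theta_\eta$ into a morphism $\sP_\Delta\to\sO_*[d-1]$ in the derived category.

\begin{prop}\label{lift}
If $\eta\in\Ann_E\J(R,\Delta)$, this morphism lifts to a morphism $\alpha_{\Delta,\eta}:\sP_\Delta\to\sO[d-1]$.
\end{prop}

\begin{proof}
The obstruction lies in $H^{d-1}$ of
\[
\mathbf R\!\Hom(\sP_\Delta,\sO_*/\sO)\simeq\mathbf R\!\varprojlim_{\sL}\RG_Z(\sL^{-1})[1],
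\]
where $\sL$ runs over the nef lattices contained in $\sP_\Delta$. By \eqref{vanishing}, every term of the limit lies in $D^{\ge d-1}$. So the obstruction group is $\varprojlim_\sL H^d_Z(\sL^{-1})$. Each component of the obstruction is zero by Lemma \ref{null}.
\end{proof}

\section{BCM test ideals with respect to the constructed algebra}

\begin{thm}\label{main}
In Setting \ref{setting}, there is a big Cohen-Macaulay $R^+$-algebra $B$ such that $\J(R,\Delta)\subseteq\tau_B(R,\Delta)$ for every $\Delta$, with equality for every admissible $\Delta$.
\end{thm}

\begin{proof}
\emph{Construction of $B$.} Let $(\Delta,\eta)$ run over all pairs with $\Delta$ admissible and $\eta\in\Ann_E\J(R,\Delta)$. Put
\[
\sG=\bigoplus_{(\Delta,\eta)}\sP_\Delta[-(d-2)].
\]
The morphisms $\alpha_{\Delta,\eta}$ define a morphism $\sG[-1]\to\sO$. Let $\sA=\sO\langle\sG\rangle$, a derived algebra on $\Y$.

For $r\ge1$, the object $\Sym^r\sG$ is a summand of a direct sum of complexes $\sP_{\Delta_1}\otimes\cdots\otimes\sP_{\Delta_r}[-r(d-2)]$. By \eqref{filtration} and Proposition \ref{depth}, the cone of $\sO\to\sA$ lies in $D^{\ge0}$, and $\RG_Z$ of this cone lies in $D^{\ge d}$. Now consider the derived $R^+$-algebra $A=\RG(\Y,\sA)$. Using \eqref{vanishing} for $\sL=\sO$, we see that $A\in D^{\ge0}$, that $\RG_\m(A)\in D^{\ge d}$, and that $H^d_Z(\sO)\to H^d_\m(A)$ is injective.

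Let $A\to B_0$ be given by Proposition \ref{discrete}, and let $B$ be the $\m$-adic completion of $B_0$. Since $H^d_Z(\sO)\ne0$, Lemma \ref{completion} shows that $B$ is a big Cohen-Macaulay $R^+$-algebra and that
\begin{equation}\label{injective}
H^d_Z(\sO)\to H^d_\m(B_0)=H^d_\m(B)\quad\text{is injective.}
\end{equation}

\emph{The inclusion $\J(R,\Delta)\subseteq\tau_B(R,\Delta)$.} Let $\eta\in0_E^{B,\Delta}$, and let $\Delta'\ge\Delta$ satisfy $m(K_R+\Delta')=\Div f$. We may assume that $S$ contains $g=f^{1/m}$. Then $gM\subseteq S$, so $g$ defines a map $M\otimes_SB\to B$. Hence the image of $\eta$ under $g:E\to H^d_\m(B)$ is zero. By \eqref{injective} and Lemma \ref{lower}, $\J(R,\Delta')\eta=0$. Summing over $\Delta'$ gives $\J(R,\Delta)\eta=0$.

\emph{The reverse inclusion.} Let $\Delta$ be admissible and $\eta\in\Ann_E\J(R,\Delta)$. Choose a nef lattice $\sL\subseteq\sP_\Delta$. The restriction of $\alpha_{\Delta,\eta}$ to $\sL$ is a class in $H^{d-1}(\Y,\sL^{-1})$. It maps to $\theta_\eta$ in $H^{d-1}(\Y,\sM)$, and by the construction of $\sA$ it maps to zero in $H^{d-1}(\Y,\sL^{-1}\otimes\sA)$. Hence $\theta_\eta$ maps to zero in $H^{d-1}(\Y,\sM\otimes\sA)$.

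By \eqref{twist}, this says that $\eta$ vanishes in $H^{d-1}((\check C\otimes_RM)\otimes_SA)$. Therefore it vanishes in
\[
H^{d-1}\bigl((\check C\otimes_RM)\otimes_SB\bigr)=H^d_\m(M\otimes_SB).
\]
Thus $\Ann_E\J(R,\Delta)\subseteq0_E^{B,\Delta}$. Matlis duality gives $\tau_B(R,\Delta)\subseteq\J(R,\Delta)$.
\end{proof}

Recall that $R$ is \emph{of klt type} if $(R,\Delta')$ is klt for some $\Delta'$. For $\Q$-Gorenstein rings essentially of finite type over $\C$, the analogue of the next statement for Schoutens' algebra is part of \cite[Theorem 8.2]{Yam}.

\begin{cor}
Suppose that $R$ is $\Q$-Gorenstein on the punctured spectrum, and let $B$ be as in Theorem \ref{main}. Then $R$ is of klt type if and only if $R\to B$ is pure.
\end{cor}

\begin{proof}
Since $R$ is local, it is of klt type exactly when $\J(R,0)=R$. By Theorem \ref{main}, this holds exactly when $E\to E\otimes_RB$ is injective. The latter is equivalent to purity \cite[Lemma 2.1(e)]{HH95}.
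\end{proof}

\section{BCM-rationality}

In this section $k$ is a field of characteristic zero, $R$ is a finitely generated $\N$-graded $k$-algebra of dimension $d\ge2$ with $R_0=k$, and $\m=R_{>0}$.

We work with graded-commutative dg $R$-algebras $A$ in nonnegative cohomological degrees. They carry a second grading, the \emph{weight}, which extends the grading of $R$ and is preserved by the differential. We write $H^j(A)_w$ for the cohomology of degree $j$ and weight $w$. Call a bidegree $(j,w)$ \emph{low} if $j\le d-2$ and $j+w\le0$, and consider the condition
\begin{equation}\label{star}
H^0(A)_0=k,\qquad H^j(A)_w=0\ \text{ for every low }(j,w)\ne(0,0).
\end{equation}

\begin{lem}\label{one variable}
Suppose that $A$ satisfies \eqref{star}. Let $0\ne\alpha\in H^a(A)_b$, where $a\ge1$ and $a+b\ge1$. Let $A[t]$ be obtained by freely adjoining a variable $t$ of degree $a-1$ and weight $b$ whose differential represents $\alpha$. Then
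\[
H^j(A)_w\to H^j(A[t])_w
\]
is injective if $j\le d-1$ and $j+w\le0$, and is bijective if $(j,w)$ is low. In particular, $A[t]$ satisfies \eqref{star}.
\end{lem}

\begin{proof}
Filter $A[t]$ by the subcomplexes $A_r=\bigoplus_{i\le r}At^i$, with $A_{-1}=0$. If $t$ has odd degree, the filtration stops at $r=1$. Let $r\ge1$ with $t^r\ne0$. Then $A_r/A_{r-1}$ is a copy of $A$ shifted by the bidegree $(r(a-1),rb)$ of $t^r$.

Since $a-1\ge0$ and $a-1+b\ge0$, subtracting this bidegree from a low bidegree gives a low bidegree. So, by \eqref{star}, for low $(j,w)$ we have
\[
H^j(A_r/A_{r-1})_w=
\begin{cases}
k\cdot t^r&\text{if }(j,w)=(r(a-1),rb),\\
0&\text{otherwise.}
\end{cases}
\]
In the first case, the composite
\[
H^j(A_r/A_{r-1})_w\to H^{j+1}(A_{r-1})_w\to H^{j+1}(A_{r-1}/A_{r-2})_w
\]
sends $t^r$ to $r\alpha t^{r-1}$. This is nonzero because $k$ has characteristic zero. Hence the connecting map is injective in every low bidegree, and $H^j(A_{r-1})_w\to H^j(A_r)_w$ is surjective there.

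Now let $j\le d-1$ and $j+w\le0$. Then $(j-1,w)$ is low, and it is not the bidegree of $t^r$, because $j-1+w<0\le r(a-1+b)$. So $H^{j-1}(A_r/A_{r-1})_w=0$, and $H^j(A_{r-1})_w\to H^j(A_r)_w$ is injective. The lemma follows by taking the colimit over $r$.
\end{proof}

\begin{thm}\label{graded}
Suppose that $R$ is Cohen-Macaulay. There is an $\N$-graded $R$-algebra whose $\m$-adic completion $B$ is a big Cohen-Macaulay $\widehat R$-algebra with
\[
\Ker\bigl(H^d_\m(R)\to H^d_\m(B)\bigr)=H^d_\m(R)_{\ge2-d}.
\]
\end{thm}

\begin{proof}
We begin with a dg model for the cohomology of the punctured spectrum, obtained from Jouanolou's device. Let $x_1,\dots,x_d$ be a homogeneous system of parameters, and put
\[
T=R[u_1,\dots,u_d]\Big/\Bigl(1-\sum_ix_iu_i\Bigr),
\]
where $u_i$ has weight $-\deg x_i$. Let $\Omega=\Omega^\bullet_{T/R}$ be the relative de Rham algebra. Since $\m T=T$, every dg algebra $A$ over $\Omega$ has $\RG_\m(A)=0$.

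Each $T_{x_i}$ is a polynomial ring over $R_{x_i}$. By the Poincar\'e lemma, the cone $Q_0$ of $R\to\Omega$ becomes acyclic after inverting any $x_i$. Therefore
\[
Q_0\simeq\RG_\m(Q_0)\simeq\RG_\m(R)[1]\simeq H^d_\m(R)[1-d].
\]
So $H^0(\Omega)=R$ and $H^{d-1}(\Omega)=H^d_\m(R)$, and all other cohomology vanishes. In particular, $\Omega$ satisfies \eqref{star}.

Well-order the homogeneous cohomology classes of $\Omega$ whose bidegree $(a,b)$ satisfies $a\ge1$ and $a+b\ge1$. Treat them in turn, taking unions at limit stages. If the image of a class in the current algebra is nonzero, adjoin a variable that kills it. Otherwise do nothing. Repeat this whole procedure on the resulting algebra, countably many times, and let $A$ be the union. By Lemma \ref{one variable} and transfinite induction:
\begin{enumerate}[(i)]
\item $A$ satisfies \eqref{star};
\item $H^{d-1}(\Omega)_w\to H^{d-1}(A)_w$ is injective for $w\le1-d$;
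\item $H^j(A)_w=0$ whenever $j\ge1$ and $j+w\ge1$.
\end{enumerate}

Put $B'=H^0(A)$. By (i), it is an $\N$-graded $R$-algebra. By (i) and (iii), $H^j(A)=0$ for $1\le j\le d-2$. So the cone $Q$ of $B'\to A$ lies in $D^{\ge d-1}$, and $H^{d-1}(Q)=H^{d-1}(A)$. Since $\RG_\m(A)=0$, we have $\RG_\m(B')\simeq\RG_\m(Q)[-1]$. Hence
\[
H^i_\m(B')=0\quad(i<d),\qquad H^d_\m(B')=\Gamma_\m(H^{d-1}(A))\subseteq H^{d-1}(A).
\]
This is compatible with the identification $H^d_\m(R)=H^{d-1}(\Omega)$. By (ii) and (iii), the kernel of $H^d_\m(R)\to H^d_\m(B')$ is $H^d_\m(R)_{\ge2-d}$. In particular $H^d_\m(B')\neq0$, because $H^d_\m(R)_w\neq0$ for arbitrarily negative $w$. Now apply Lemma \ref{completion} to $B'_\m$ over $R_\m$.
\end{proof}

Let $a(R)$ denote the largest $w$ with $H^d_\m(R)_w\neq0$.

\begin{thm}\label{classification}
Suppose that $k$ is algebraically closed and $R$ is a standard graded domain. The following are equivalent.
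\begin{enumerate}
\item $R_\m$ is BCM-rational.
\item $R$ is Cohen-Macaulay and $a(R)\le1-d$.
\item $\Proj R\subseteq\mathbb P(R_1)$ has minimal degree, that is, its degree is its codimension plus one.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\x=x_1,\dots,x_d$ be a linear system of parameters. If $R$ is Cohen-Macaulay, then $R/(\x)$ has top degree $a(R)+d$, and its length is the degree of $\Proj R$. So in that case (2) and (3) both say that $\m^2\subseteq(\x)$. Varieties of minimal degree are arithmetically Cohen-Macaulay \cite{EH}, so (2) and (3) are equivalent. Theorem \ref{graded} shows that (1) implies (2).

Assume (2), and let $B$ be a big Cohen-Macaulay $R_\m$-algebra. The module $R/(\x)$ embeds in $H^d_\m(R)$ and contains its socle, and $B/(\x)B$ embeds in $H^d_\m(B)$. So it suffices to show that $R/(\x)\to B/(\x)B$ is injective. Its kernel is a proper ideal and $\m^2\subseteq(\x)$, so every element of the kernel is represented by some $z\in R_1$. Write $z=\sum u_ix_i$ with $u_i\in B$.

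The kernel of the map $k[X_1,\dots,X_d,Z]\to R$ given by $X_i\mapsto x_i$ and $Z\mapsto z$ is generated by an irreducible form $\Phi$ that is monic in $Z$. The form $\Phi(X,\sum u_iX_i)\in B[X]$ vanishes at $\x$. Since $\x$ is $B$-regular, all its coefficients lie in $(\x)B$. Thus the identity $\Phi(X,\sum c_iX_i)=0$, viewed as a system of polynomial equations over $k$ in $c_1,\dots,c_d$, has a solution in the nonzero ring $B/(\x)B$. By the Nullstellensatz it has a solution in $k^d$. Since $\Phi$ is irreducible, $\Phi=Z-\sum c_iX_i$. Hence $z\in(\x)R$.
\end{proof}

\begin{eg}\label{hypersurface}
Let $R$ be the homogeneous coordinate ring of a smooth hypersurface of degree $e\ge3$ in $\mathbb P^d_\C$, where $d\ge3$. Then $H^d_\m(R)_w$ is dual to $R_{e-d-1-w}$. The algebra $B$ of Theorem \ref{graded} therefore satisfies
\[
\tau_B(\widehat R,0)=\m^{e-2}\widehat R\ \subsetneq\ \m^{\max\{e-d,0\}}\widehat R=\J(\widehat R,0).
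\]
For $3\le e\le d$, the ring $R_\m$ is an isolated Gorenstein rational singularity that is not BCM-rational. This disproves \cite[Conjecture 3.9]{MS} in every dimension $d\ge3$.

For instance, let $R=\C[x_1,x_2,x_3,z]/(z^3+x_1^3+x_2^3+x_3^3)$. The class $[z^2/x_1x_2x_3]$ has weight $-1$, so $z^2\in(x_1,x_2,x_3)B$. Thus the finitely generated algebra $R_\m[v_1,v_2,v_3]/(z^2-\sum v_ix_i)$ maps to a big Cohen-Macaulay algebra. Its reductions modulo $p\gg0$ do not, because the reductions of $R_\m$ are $F$-rational and hence BCM-rational \cite[Proposition 3.5]{MS}. So \cite[Question 1]{Yam} has a negative answer, for every choice of ultrafilter.
\end{eg}

A \emph{seed} is an algebra that maps to a big Cohen-Macaulay algebra. Over a complete local domain of positive characteristic, Dietz proved that integral extensions and tensor products of seeds are seeds \cite[Theorems 6.9 and 8.4]{Die}. Both statements fail in characteristic zero.

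\begin{cor}\label{seeds}
Let $P=k[y_1,y_2,y_3]$ and let $R$ be its third Veronese subring, with the standard grading. Let $B$ be as in Theorem \ref{graded}. Then $B$ and $\widehat P$ are big Cohen-Macaulay $\widehat R$-algebras, but $B\otimes_{\widehat R}\widehat P$, which is a module-finite extension of $B$, is not a seed.
\end{cor}

\begin{proof}
The extension is module-finite and injective because $R\to P$ is finite and split. The class $[(y_1y_2y_3)^2/y_1^3y_2^3y_3^3]\in H^3_\m(R)$ has weight $-1$. Hence $(y_1y_2y_3)^2\in(y_1^3,y_2^3,y_3^3)B$. If the tensor product mapped to a big Cohen-Macaulay algebra $B''$, then $y_1^3,y_2^3,y_3^3$, and hence $y_1,y_2,y_3$, would be regular on $B''$. The relation above would give $1\in(y_1,y_2,y_3)B''$, a contradiction.
\end{proof}

Dietz and R.G.\ call a seed \emph{rational} if it maps to an ultraproduct of seeds over the positive characteristic approximations of the base ring. They prove that a tensor product of two rational seeds is again one \cite[Theorem 3.3]{DRG}. By Corollary \ref{seeds}, there are seeds that are not rational. This answers \cite[Question 2.7]{DRG}.

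\section{Further questions and remarks}

Admissibility is used in Theorem \ref{main} to make $M$ invertible on the punctured spectrum. The same hypothesis appears in MacCrimmon's comparison of weak and strong $F$-regularity \cite{Mac}. We have not been able to remove it.

\begin{question}
In Setting \ref{setting}, is there a big Cohen-Macaulay $R^+$-algebra $B$ with $\tau_B(R,\Delta)=\J(R,\Delta)$ for every $\Delta$?
\end{question}

Theorem \ref{graded} is in the spirit of Roberts' example \cite{Rob}, which shows that solid closure is too large in characteristic zero. Here the same defect appears for big Cohen-Macaulay algebras, over rational singularities. Our construction does not produce $R^+$-algebras. In fact, the algebra $B$ of Corollary \ref{seeds} maps to no big Cohen-Macaulay $\widehat R^+$-algebra, since $\widehat P\subseteq\widehat R^+$. So the following remains open, although the approach to it through \cite[Question 1]{Yam} is ruled out by Example \ref{hypersurface}.

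\begin{question}
In Setting \ref{setting}, suppose that $K_R+\Delta$ is $\Q$-Cartier. Does $\J(R,\Delta)\subseteq\tau_B(R,\Delta)$ hold for every big Cohen-Macaulay $R^+$-algebra $B$?
\end{question}

\end{document}
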